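\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\hh}{\mathfrak h}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title{The essential minimum of the Faltings height\\ in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} Let $\mu_g$ be the essential minimum of the stable Faltings height on the moduli space $A_g$ of principally polarized abelian varieties of dimension $g$. We prove that
\[
\mu_g=\Big(\frac12-\frac1\pi\Big)\,g\log g+O(g).
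\]
In particular, for large $g$ the abelian varieties whose height is comparable to Bost's linear lower bound are not Zariski dense. The same formula describes the smallest Petersson norms of Siegel cusp forms with integral Fourier coefficients.

\section{Introduction}
Let $A$ be an abelian variety of dimension $g$ over $\overline\Q$. We denote by $h(A)$ its stable Faltings height, normalized by $\|\alpha\|^2=(2\pi)^{-g}|\int_{A(\C)}\alpha\wedge\overline\alpha|$. The basic lower bound is the following (cf. \cite{Bos}).

\begin{thm}[Bost]
We have $h(A)\geq-\frac g2\log 2\pi$.
\end{thm}

Powers of an elliptic curve show that the infimum of $h$ in dimension $g$ is indeed of linear size. These are very special points of $A_g$. The invariant which ignores special points is the \emph{essential minimum}
\[
\mu_g=\inf\big\{t:\ \{x\in A_g(\overline\Q): h(x)\leq t\}\text{ is Zariski dense in }A_g\big\}.
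\]
For elliptic curves it has been studied in detail (cf. \cite{BMR,BMQS}), although no closed formula is known.

\begin{thm}[Burgos Gil--Menares--Rivera-Letelier]
We have $-0.748629\leq\mu_1\leq-0.748622$.
\end{thm}

For large $g$ we know of no result in the literature which decides even the sign of $\mu_g$.

\textbf{Question A:} How does $\mu_g$ grow with $g$?

Lower bounds for $\mu_g$ come from modular forms. Let $f$ be a Siegel modular form of weight $k>0$ for $\Gamma=\Sp_{2g}(\Z)$, and put
\[
\|f\|(Z)=|f(Z)|\det(4\pi Y)^{k/2},\qquad u_f=\tfrac1k\log\|f\|\qquad(Z=X+iY).
\]
We call $f$ \emph{integral} if its Fourier coefficients are integers. In this case $h\geq-\sup u_f$ outside the divisor of $f$.

\textbf{Question B:} How small can $\sup u_f$ be for a non-zero integral cusp form?

We answer both questions up to an error $O(g)$. Write $(a)_n=a(a+1)\cdots(a+n-1)$ and $c_k=4^{-k}\binom{2k}k$. For $1\leq k\leq g$ put
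\begin{align}
\kappa_k&=-\frac14\Big(2\frac{\zeta'(1-2k)}{\zeta(1-2k)}+1+\frac12+\cdots+\frac1{2k-1}\Big),\notag\\
w_k&=\Big(\frac{c_k}{2k-1}\Big)^2\frac{(g-k+1)_{2k}}{(g-k+\frac32)_{2k-1}}+\sum_{j=0}^{k-1}(4j+1)c_j^2\frac{(g-j+1)_{2j}}{(g-j+\frac12)_{2j+1}},\label{weights}
\end{align}
and let $\hh_g=\sum_{k=1}^gw_k\kappa_k$.

\begin{thm}\label{main}
There is an absolute constant $C$ such that for all $g\geq2$:

(i). $\mu_g=-\inf_f\sup u_f$, where $f$ runs over the non-zero integral cusp forms;

(ii). $\hh_g\leq\mu_g\leq\hh_g+Cg$;

(iii). $|\mu_g-(\frac12-\frac1\pi)g\log g|\leq Cg$.
\end{thm}

The proof has two halves. In Sections 2 and 3 we show that $\hh_g$ is the normalized height of $A_g$, and we find its asymptotics. A formula of this shape is predicted by the work of K\"ohler \cite{Ko} and of Maillot--R\"ossler \cite{MR}. The case $g=1$ is due to Bost and K\"uhn \cite{Ku}, and the case $g=2$ was treated by Jung and von Pippich \cite{JP}. We start from their Riemann--Roch approach for abelian schemes, as in \cite{Ko,MR}, and remove the boundary terms by isogenies: these preserve the class under study, but divide the boundary divisor by $n$. Zhang's inequality then gives the lower bound (Section 4).

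The second half is the upper bound (Section 5), for which Zhang's inequalities lose a factor of order $g^2$. Starting from one small form, we take a Hecke norm whose logarithmic size is almost constant on $A_g$. Its derivatives are again small, and we prove that they span a linear system of almost full volume. So the existence of one small form forces the height of $A_g$ to be large.

Throughout, $g\geq2$ and $N=g(g+1)/2$.

\section{The height of the moduli space}

\subsection{Arithmetic Chern classes of the Hodge bundle}
Let $\Lambda$ be the ring of symmetric polynomials over $\Q$ in $x_1,\ldots,x_g$. Let $p_j=\sum x_i^j$ and $I=(p_2,p_4,\ldots,p_{2g})$. The quotient $\Lambda/I$ is the cohomology ring of the Lagrangian Grassmannian. It vanishes in degrees $>N$, it is spanned by $p_1^N$ in degree $N$, and it satisfies the hard Lefschetz theorem for $p_1$.

\begin{defn}\label{defw}
Write $p_1^{N+1}=\sum_{k=1}^gp_{2k}Q_k$ with homogeneous $Q_k\in\Lambda$. We define $w_k\in\Q$ by
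\[
2k\,p_{2k-1}Q_k\equiv(N+1)\,w_k\,p_1^N\pmod I.
\]
\end{defn}

We shall see in Section 3 that these are the numbers (\ref{weights}). Applying $\sum\partial/\partial x_i$ to $p_1^{N+1}=\sum p_{2k}Q_k$ gives
\begin{equation}\label{sumw}
w_1+\cdots+w_g=g.
\end{equation}

Let $(\ell,m)$ be $(2,4)$ or $(3,3)$. Put $\mathcal O=\Z[1/\ell,e^{2\pi i/m}]$, with fraction field $K\subset\C$. In this section an arithmetic variety is an integral regular scheme, flat and projective over $\mathcal O$. Its arithmetic degree map has values in $\R_\ell=\R/\Q\log\ell$, and $\adeg\,a(\eta)=\frac12\int\eta$. Since $\ell$ is a unit, multiplying a metric by a power of $\ell$ does not change rational arithmetic Chern classes.

A smooth projective cone decomposition defines a toroidal compactification $\mathcal X$ of the moduli scheme with level $m$ structure. It is smooth and projective over $\mathcal O$, and it carries a semi-abelian scheme (cf. \cite[IV.6.7, V.5.8]{FC}). Let $\overline E$ be its Hodge bundle, with the metric
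\[
\langle\alpha,\beta\rangle=\frac i{2\pi}\int\alpha\wedge\overline\beta\wedge\frac{\theta^{g-1}}{(g-1)!},
\]
where $\theta$ is the class of the polarization. Then $\overline\lambda=\det\overline E$ has the metric of the introduction, and we denote its first Chern form by $\omega$.

We use the arithmetic Chow rings with log-log forms of \cite{BKK}. The bundle $\overline E$ has Chern classes in these rings. They are compatible with pull-back by morphisms of normal crossing pairs, and they obey the usual formula for a change of metric. Moreover, log-log forms satisfy Stokes' formula and compute the Deligne cohomology of the compact variety. For $Q\in\Lambda$ we write $\widehat Q(\overline E)$ for the associated class, and we set
\[
z_k=\widehat p_{2k}(\overline E)-4k\kappa_k\,a\big(p_{2k-1}(\overline E)\big).
\]

\begin{thm}\label{height}
For a suitable cone decomposition, $\adeg(z_k\widehat Q(\overline E))=0$ for all $1\leq k\leq g$ and all $Q\in\Lambda$ of degree $N+1-2k$. Consequently
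\[
\adeg\,\widehat c_1(\overline\lambda)^{N+1}=(N+1)\,\hh_g\int_{\mathcal X(\C)}\omega^N\qquad\text{in }\R_\ell.
\]
\end{thm}

The second statement follows from the first by Definition~\ref{defw}. We prove the first in the next two subsections.

\subsection{The case of abelian schemes}
For $\ell=2$ the following result is due to K\"ohler \cite{Ko}. The argument for $\ell=3$ is that of \cite{MR}.

\begin{prop}\label{abelian}
Let $\overline E$ be the Hodge bundle of a principally polarized abelian scheme $A$ over an arithmetic variety $\mathcal S$. Then $\adeg(z_k\cdot x)=0$ for every $k\geq1$ and every arithmetic class $x$ of complementary degree.
\end{prop}
\begin{proof}
We use the equivariant arithmetic Gauss--Bonnet formula of \cite[\S7]{MR}, which is the arithmetic fixed point formula (cf. \cite{Ta}) applied to the de Rham complex. Let $f$ be a smooth projective $\mu_\ell$-equivariant K\"ahler fibration over $\mathcal S$, with locally free Hodge sheaves, whose fixed scheme is finite \'etale over $\mathcal S$. Then the formula reads
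\[
\sum_{p,q}(-1)^{p+q}\,\widehat{\rm ch}_{\mu_\ell}(R^qf_*\Omega^p,h^{L^2})=f^{\mu_\ell}_*\big(1-a(R_{\mu_\ell}(Tf))\big).
\]
Here $R_{\mu_\ell}$ is additive. On a line bundle with eigenvalue $\xi$ and first Chern class $x$ it equals $r(\xi,x)-r(\overline\xi,-x)$, where
\[
r(\xi,x)=\sum_{n\geq0}\Big(\partial_s{\rm Li}_s(\xi)|_{s=-n}+\frac{H_n}2{\rm Li}_{-n}(\xi)\Big)\frac{x^n}{n!},\qquad H_n=\sum_{j=1}^n\frac1j.
\]

Apply this to $A\otimes_\Z\Z[e^{2\pi i/\ell}]$, polarized by means of the trace form, with $2\pi$ times the polarization as K\"ahler form. Up to powers of $\ell$ in the metrics, its Hodge cohomology is the exterior algebra on $\bigoplus_\xi(\overline E\oplus\overline E^\vee)$, where $\xi$ runs over the primitive $\ell$-th roots of unity. Put $L(s)=\sum_\xi{\rm Li}_s(\xi)=(\ell^{1-s}-1)\zeta(s)$. We divide both sides by the degree of the fixed scheme and take logarithms. Since
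\[
\log\frac{1-\xi e^x}{1-\xi}=-\sum_{n\geq1}{\rm Li}_{1-n}(\xi)\frac{x^n}{n!},
\]
the part of degree $2k$ is
\[
-\frac{2L(1-2k)}{(2k)!}\,\widehat p_{2k}(\overline E)=\frac{2L'(1-2k)+H_{2k-1}L(1-2k)}{(2k-1)!}\,a\big(p_{2k-1}(\overline E)\big).
\]
At $1-2k$ the functions $L'/L$ and $\zeta'/\zeta$ differ by an element of $\Q\log\ell$. So $z_k$ vanishes after extending coefficients to $\Q(\xi)$. This suffices, because $\R\cap\Q(\xi)\log\ell=\Q\log\ell$.
\end{proof}

\subsection{Removing the boundary by isogenies}
Choose $g'\geq4g$ so large that, in degrees $\leq4g$, the rational cohomology of the open complex moduli space of genus $g'$ and level $m$ is generated by the Chern classes of the Hodge bundle. This is possible by Borel's stability theorem \cite{Bor}. Let $\mathcal Y$ be a smooth projective toroidal compactification in genus $g'$, of relative dimension $N'$, whose generic fibre $Y$ has a simple normal crossing boundary $D'$.

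The quadratic forms in $g$ variables make up a face of the cone of semi-positive forms in $g'$ variables. We define $\mathcal X$ by the decomposition induced on this face. Let $X$ be its generic fibre and $D$ the boundary of $X$. Fix $k\leq g$ and put $d=2k-1$. Denote by $z'_k$ the analogue of $z_k$ on $\mathcal Y$.

\begin{lem}\label{delta}
There is a $\Q$-linear map $\delta:{\rm CH}_d(Y)_\Q\to\R_\ell$ with the following properties.

(i). Let $f:\mathcal S\to\mathcal Y$ be a morphism of arithmetic varieties such that $f^{-1}D'$ is a normal crossing divisor or is empty. Let $x$ be an arithmetic class of degree complementary to $2k$, with generic fibre $x_K$. Then $\adeg(f^*z'_k\cdot x)=\delta(f_*x_K)$.

(ii). Let $\mathcal K$ be the kernel of $H^{2d}(Y_\C,\Q)\to H^{2d}(Y_\C\setminus D',\Q)$. If $y$ is orthogonal to $\mathcal K$, then $\delta(y)=0$.
\end{lem}
\begin{proof}
By the theorem of Esnault and Viehweg \cite{EV}, $p_{2k}(E)=0$ in ${\rm CH}^{2k}(Y)_\Q$. The form $p_{2k}(\overline E)$ also vanishes, by the curvature formula for Hodge bundles. Hence $z'_k=(\sum V_{\mathfrak p},0)+a(\eta)$, where the $V_{\mathfrak p}$ are cycles in finitely many closed fibres and $\eta$ is a smooth closed form. Put
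\[
\delta(y)=\frac12\int_{y(\C)}\eta+\sum_{\mathfrak p}\deg(V_{\mathfrak p}\cdot y_{\mathfrak p})\log{\rm N}\mathfrak p,
\]
where $y_{\mathfrak p}$ is the specialization of $y$. Then (i) is the projection formula. By smooth and proper base change, $\delta(y)$ depends only on the class of $y$ in $H_{2d}(Y_\C,\Q)$.

The boundary of the minimal compactification over $\mathcal O$ has codimension $g'\geq2d+2$, and $\lambda$ is ample on this compactification. By prime avoidance we can therefore find $N'-2d$ sections of powers of $\lambda$ which intersect properly in a scheme disjoint from the boundary. Let $S$ be the cycle of its generic fibre. Its class is a positive multiple of $\lambda^{N'-2d}$.

For a symmetric polynomial $P$ of degree $d$, the cycle $P(E)\cap S$ is orthogonal to $\mathcal K$. It is also killed by $\delta$: apply (i) and Proposition~\ref{abelian} to regular alterations \cite{dJ} of the closures of the components of $S$.

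Now let $y$ be as in (ii). By hard Lefschetz for the Lagrangian Grassmannian, we can choose $P$ such that $y$ and $P(E)\cap S$ have the same pairing with every polynomial in the Chern classes of $E$. These polynomials and $\mathcal K$ span $H^{2d}(Y_\C,\Q)$, by the choice of $g'$. So the two cycles are homologous, and $\delta(y)=0$.
\end{proof}

We next glue the universal abelian scheme to a constant one along torsion subgroups, in the manner of \cite{FK}.

\begin{lem}\label{glue}
For every power $n$ of $\ell$ there are an arithmetic variety $\mathcal X_n$, an alteration $\pi_n:\mathcal X_n\to\mathcal X$ with $\pi_n^{-1}D$ a normal crossing divisor, and a morphism $f_n:\mathcal X_n\to\mathcal Y$, such that $f_n^*z'_k=\pi_n^*z_k$. On the generic fibre,
\[
f_n^*\lambda\cong\pi_n^*\lambda,\qquad f_n^*D'=\tfrac1n\,\pi_n^*D.
\]
\end{lem}
\begin{proof}
Let $B$ be an elliptic curve over $\Z[1/\ell]$, say $y^2=x^3-x$ for $\ell=2$ and $y^2+y=x^3$ for $\ell=3$. Let $A$ be the universal abelian scheme. Over a finite \'etale cover of the open part of $\mathcal X$ there is an isomorphism $A[n]\cong B^g[n]$ which inverts the Weil pairing. The quotient $A'$ of $A\times B^g$ by its graph has a principal polarization, whose pull-back is $n$ times the product polarization. After a further such cover, $A'\times B^{g'-2g}$ has a level $m$ structure and defines a map to $\mathcal Y$. By \cite{dJ}, both maps extend to an alteration $\mathcal X_n$ of the required kind.

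The isogeny $A\times B^g\to A'$ and its dual extend to the semi-abelian schemes over $\mathcal X_n$ (cf. \cite[I.2.7]{FC}). As $n$ is invertible, they induce isomorphisms of Hodge bundles, which multiply the metrics by $n$. Up to such factors, $f_n^*\overline E$ is thus the orthogonal sum of $\pi_n^*\overline E$ and a bundle coming from $\mathcal O$. This proves the statements on $z_k$ and $\lambda$.

Let $v$ be the valuation of a prime divisor of the generic fibre. It gives monodromy forms $b_A$ and $b_{A'}$ on the character groups of the toric parts. By the construction of the toroidal charts (cf. \cite[IV.5.7, IV.6.7]{FC}), the multiplicities of $\pi_n^*D$ and $f_n^*D'$ at $v$ are $\psi(b_A)/m$ and $\psi(b_{A'})/m$. Here $\psi$ is the function which is linear on each cone and equal to $1$ on the primitive generators of the rays. It is the same function in both cases, by our choice of $\mathcal X$.

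The map $A\to A'$ is a closed immersion whose cokernel has good reduction, so it identifies the toric parts. It pulls back the polarization of $A'$ to $n$ times that of $A$. Hence $b_{A'}=b_A/n$, and the last equality follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{height}]
Put $y_n=(\deg\pi_n)^{-1}f_{n*}\pi_n^*(Q(E)\cap[X])$. By Lemmas~\ref{delta} and \ref{glue}, we have $\delta(y_n)=\adeg(z_k\widehat Q(\overline E))$ for every $n$.

We claim that $\langle y_n,\beta\rangle\to0$ for $\beta\in\mathcal K$. By \cite[8.2.8]{De}, $\beta$ is a sum of Gysin images of classes $\beta_i$ on the components of $D'$. Choose an ample class $H$ on $X$ such that $H-D$ is ample. Choose also an ample class $H'$ on $Y$ such that $a\lambda-H'$ is effective and supported on $D'$ for some $a>0$ (cf. \cite[V.5.8]{FC}). Smooth representatives of $\beta_i$ and $Q(E)$ are bounded by multiples of powers of K\"ahler forms. So, with a constant $C$ independent of $n$,
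\[
|\langle y_n,\beta\rangle|\leq\frac C{\deg\pi_n}\,f_n^*D'\cdot f_n^*H'^{\,d-1}\cdot\pi_n^*H^{N-d}\leq\frac Cn\,(a\lambda)^{d-1}\cdot H^{N-d+1}.
\]
The second inequality uses Lemma~\ref{glue} and the nefness of $f_n^*H'$ and $\lambda$. This proves the claim.

The $y_n$ thus define rational vectors in the finite dimensional space $\mathcal K^\vee$ which tend to $0$. So $0$ lies in their real affine span, and hence in their rational affine span. In other words, some finite sum $y=\sum a_ny_n$ with $a_n\in\Q$ and $\sum a_n=1$ is orthogonal to $\mathcal K$. Then $\adeg(z_k\widehat Q(\overline E))=\delta(y)=0$.
\end{proof}

\section{Computation of the weights}
Up to normalization, the numbers of Definition~\ref{defw} are eigenweights in the sense of Feng, Yun and Zhang \cite{FYZ}. Feng \cite{Fe} expresses such eigenweights through characters of symmetric groups. For the asymptotics we need a formula without cancellation.

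\begin{prop}\label{closed}
The numbers $w_k$ of Definition~\ref{defw} are given by (\ref{weights}).
\end{prop}
\begin{proof}
Let $\Delta(x)=\prod_{i<j}(x_i-x_j)$ and $\beta=(2g-1,\ldots,3,1)$. For $\nu\in\Z^g$ put
\[
\mathsf F(\nu)=[x^\nu]\,\Delta e^{p_1}=\Delta(\nu)/\textstyle\prod\nu_i!,
\]
which is zero if some $\nu_i<0$.

For $P\in\Lambda$, write the part of $\Delta P$ which is odd in every variable as $x_1\cdots x_g\Delta(x^2)\mathcal I(P)$. The map $\mathcal I$ has values in $\Q[p_2,\ldots,p_{2g}]$, is linear over this ring, and lowers degrees by $N$. We have $\mathcal I(p_1^N)=N!\,\mathsf F(\beta)$. On the part of degree $2k$ of this ring, the functional
\[
H\mapsto\sum_i[x^{\beta+2ke_i}]\,x_1\cdots x_g\Delta(x^2)H
\]
is the Hall product with the $k$-th power sum, in the variables $x_i^2$. So it sends $p_{2k}$ to $k$, and it kills products of elements of positive degree. Apply it to $\mathcal I(p_1^{N+1}p_{2k-1})=\sum_jp_{2j}\mathcal I(Q_jp_{2k-1})$. With $a=2k$ and $b=1-2k$, we obtain
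\begin{equation}\label{double}
\frac{w_k}2=\sum_{i,j}\frac{\mathsf F(\beta+ae_i+be_j)}{\mathsf F(\beta)}.
\end{equation}

Put $\varphi(y)=\prod_i(y-\beta_i)/\Gamma(y+1)$. For $n\in\Z$ let $R_n(y)=\varphi(y+n)/\varphi(y)$, a rational function. For $n\neq0$ we have
\[
\mathsf F(\beta+ne_i)/\mathsf F(\beta)=n^{-1}{\rm Res}_{\beta_i}R_n,
\]
and the same holds for any tuple of distinct non-negative integers in place of $\beta$. With $q(y)=y(y-2g-1)$ we also have
\begin{equation}\label{rec}
R_{n-2}(y)=q(y+n)R_n(y),\qquad R_{n-2}(y+2)=q(y+2)R_n(y).
\end{equation}
Let $\mathfrak r$ denote the sum of the residues at the odd integers; it is invariant under $y\mapsto y+2$. Put $r_k=\mathfrak r(R_{2k})$ and $s_k=\mathfrak r(R_{1-2k})$. The odd poles of $R_a$ and all the poles of $R_b$ lie among the $\beta_i$. So $R_b=\Pi_k+V_k$, with $\Pi_k$ a polynomial and $V_k=s_k/y+O(y^{-2})$ at infinity.

Fix $i$ in (\ref{double}). If $\beta+ae_i$ has two equal entries, then ${\rm Res}_{\beta_i}R_a=0$, and the sum over $j$ vanishes by antisymmetry. Otherwise, since $a+b=1$, replacing $\beta$ by $\beta+ae_i$ multiplies $R_b$ by
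\[
1+ab\Big(\frac1{y-\beta_i-a}-\frac1{y-\beta_i+b}\Big).
\]
The sum over $j$ is then computed by the coefficient of $y^{-1}$ at infinity. This gives
\[
\frac{w_k}2=\frac{r_ks_k}{ab}+\Xi_k,\qquad\Xi_k=\mathfrak r\Big(R_{2k}(y)\big(\Pi_k(y+2k)-\Pi_k(y+2k-1)\big)\Big).
\]
Clearly $\Xi_1=r_1$. Writing $[\,\cdot\,]_+$ for the polynomial part, we get from (\ref{rec})
\begin{align*}
\Pi_{k+1}(y+2k+2)&=q(y+2k+2)\Pi_k(y+2k)+[q(y+2k+2)V_k(y+2k)]_+,\\
\Pi_{k+1}(y+2k+1)&=q(y+2)\Pi_k(y+2k+1)+[q(y+2)V_k(y+2k+1)]_+.
\end{align*}
The two brackets differ by the constant $(4k+1)s_k$. Multiplying by $R_{2k+2}$ and using (\ref{rec}) again, we find $\Xi_{k+1}=\Xi_k+(4k+1)s_kr_{k+1}$.

It remains to compute $r_k$ and $s_k$. Put $z=y+\frac{n+1}2-g$, $e=1-\frac n2$ and $t=e^2-(g+\frac12)^2$. Then $q(y+n)=z^2-2ez+t$ and $q(y+2)=z^2+2ez+t$. For every polynomial $P$, (\ref{rec}) gives
\[
\mathfrak r(P(z)R_{n-2})=\mathfrak r\big(P(z)q(y+n)R_n\big)=\mathfrak r\big(P(z+2)q(y+2)R_n\big).
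\]
Taking $P=1$ and $P=z-1$, we get
\[
\mathfrak r(R_{n-2})=\mathfrak r(z^2R_n)+t\,\mathfrak r(R_n),\qquad(2e+1)\mathfrak r(z^2R_n)+t\,\mathfrak r(R_n)=0.
\]
Hence $(2e+1)\mathfrak r(R_{n-2})=2et\,\mathfrak r(R_n)$. We have $r_1=1/(2g+1)$. We also have $s_1=-N$, because $\sum_j\mathsf F(\beta-e_j)=N\mathsf F(\beta)$. By induction,
\[
s_k=(-1)^kc_k\,(g-k+1)_{2k},\qquad r_{k+1}=\frac{(-1)^kc_k}{2\,(g-k+\frac12)_{2k+1}}.
\]
Substituting these values yields (\ref{weights}).
\end{proof}

For example, the weights are $(1,1)$ for $g=2$ and $(\frac87,\frac57,\frac87)$ for $g=3$.

\begin{cor}\label{asym}
We have $\hh_g=(\frac12-\frac1\pi)g\log g+O(g)$.
\end{cor}
\begin{proof}
Write $w_k=w'_k+w''_k$ for the two positive terms of (\ref{weights}). The quotient of rising factorials in $w_k'$ lies between $g-k$ and $g+k$. Moreover $(c_k/(2k-1))^2=\binom{1/2}k^2=O(k^{-3})$, and by Parseval's formula
\[
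\sum_{k\geq0}\binom{1/2}k^2=\frac1{2\pi}\int_0^{2\pi}|1+e^{it}|\,dt=\frac4\pi.
\]
Hence $\sum w'_k=(\frac4\pi-1)g+O(1)$ and $\sum w'_k\log k=O(g)$.

By the convergence of Wallis' product, the $j$-th term of $w''_k$ is $O\big(((g+\frac12)^2-j^2)^{-1/2}\big)$. So $w''_k=O(1)$ and $\sum w''_k\log(g/k)=O(g)$. Together with (\ref{sumw}) this gives
\[
\sum w_k\log k=\Big(2-\frac4\pi\Big)g\log g+O(g).
\]
Finally, the functional equation gives $\zeta'(1-2k)/\zeta(1-2k)=-\log k+O(1)$, so that $\kappa_k=\frac14\log k+O(1)$.
\end{proof}

\section{Small modular forms and the lower bound}
From now on $C$ denotes absolute constants, which may change from line to line. We write $dx$ for the invariant probability measure on $A_g(\C)$, and $dd^c=\frac i\pi\partial\overline\partial$.

Let $\mathcal A_g^*$ be the minimal compactification over $\Z$. The Hodge bundle $\lambda$ is an ample $\Q$-line bundle on it, and the sections of its powers are the integral modular forms. The height of $\overline\lambda$ on $A_g(\overline\Q)$ is $h$ (cf. \cite[Chapter V]{FC}).

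\subsection{Reduction theory and theta constants}
\begin{lem}\label{red}
Every point of $A_g(\C)$ has a representative $X+iY$ such that $|X_{ij}|\leq\frac12$ and the eigenvalues of $Y$ lie in $[C^{-g},C^gy]$, where $y=1/(Y^{-1})_{11}$. The points having such a representative with $y>t$ form a set of measure at most $(\pi/t)^g/g!$.
\end{lem}
\begin{proof}
Maximize $\det Y$ in the orbit, reduce $Y^{-1}$ in the sense of Hermite, and then reduce $X$ modulo $1$. This gives $Y=U\,{\rm diag}(d_i)\,{}^tU$, where $U$ is upper triangular and unipotent with $|U_{ij}|\leq\frac12$ for $i<j$. Moreover $d_1=y$, $d_i\geq\frac34d_{i+1}$ and $d_g\geq\sqrt3/2$. As $\|U^{\pm1}\|\leq C^g$, the first statement follows. The period lattice contains a vector of squared length $1/y$. So the second statement follows from Siegel's mean value formula for symplectic lattices (cf. \cite{BS}).
\end{proof}

Let $M\leq4^g$ be the number of even theta constants $\vartheta$, and let $e_i$ be the $i$-th elementary symmetric function of the $\vartheta^8$. It is an integral modular form of weight $4i$, and $e_1,\ldots,e_M$ have no common zero on $\mathcal A_g^*(\C)$ (cf. \cite[Chapter V]{Ig}). Put
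\[
\tau=\frac1{8M!}\log\sum_{i=1}^M\|e_i\|^{2M!/i}.
\]
Then $\|\cdot\|_0=e^{-\tau}\|\cdot\|$ is a Fubini--Study metric on $\lambda$, with Chern form $\omega_0=\omega+dd^c\tau$. All algebraic points of $\mathcal A_g^*$ have non-negative height for this metric. The function $\tau$ tends to $+\infty$ at the boundary.

\begin{lem}\label{aux}
With $y$ as in Lemma~\ref{red}, we have
\[
\tau\leq Cg^2+g\log(1+y),\qquad\log\|e_M\|\leq C^g-y.
\]
Moreover, there are algebraically independent integral cusp forms $\varphi_0,\ldots,\varphi_N$, of weights $k_i\leq C^g$, with $\log\|\varphi_i\|\leq C^g$.
\end{lem}
\begin{proof}
At a reduced point the theta series give $|\vartheta|\leq C^{g^2}$. If $n_1\in\frac12+\Z$, then ${}^tnYn\geq y/4$. So $|\vartheta|\leq C^{g^2}e^{-\pi y/8}$ for one even characteristic. As $\det Y\leq C^{g^2}y^g$, we get the two inequalities, and also $\log\|e_Me_i\|\leq C^g$ for $0\leq i\leq M$. These forms generate the field $\C(e_1,\ldots,e_M)$, which has transcendence degree $N+1$. We choose the $\varphi_i$ among them.
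\end{proof}

\subsection{Truncated metrics}
Fix a smooth concave non-decreasing function $\chi$ which equals $t$ for $t\leq0$ and is constant for $t\geq1$. For $b>0$ let $\overline\lambda_b$ be $\lambda$ with the metric
\[
\|\cdot\|_b=e^{b+\chi(\tau-b)}\|\cdot\|_0\leq\min\big(\|\cdot\|,e^{b+1}\|\cdot\|_0\big).
\]
Near the boundary this is a constant multiple of $\|\cdot\|_0$. Its Chern form $\omega_b=\chi'\omega+(1-\chi')\omega_0-\chi''d\tau\wedge d^c\tau$ is semi-positive. Let
\[
\hh(b)=\frac{\overline\lambda_b^{N+1}}{(N+1)\lambda^N}
\]
be the corresponding normalized height of $\mathcal A_g^*$.

\begin{lem}\label{trunc}
We have $\hh_g\leq\hh(b)\leq\hh_g+\int\max(\tau-b,0)\,dx$.
\end{lem}
\begin{proof}
Put $\beta=\log(\|\cdot\|/\|\cdot\|_b)$, so that $0\leq\beta\leq\max(\tau-b,0)$, and put $I_i=\int\beta\,\omega_b^i\omega^{N-i}/\int\omega^N$. Pull back to $\mathcal X$ and use Theorem~\ref{height} with the formula for a change of metric. We find that the real number
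\[
\hh(b)-\hh_g-\frac1{N+1}\sum_{i=0}^NI_i
\]
lies in $\Q\log\ell$. It does not depend on $\ell\in\{2,3\}$, so it is zero (this use of two levels is as in \cite{BBK}). Since $\omega_b-\omega=dd^c\beta$, Stokes' formula gives $0\leq I_N\leq\cdots\leq I_0$, and the lemma follows.
\end{proof}

We shall use two general theorems on a semi-positive adelic line bundle which is ample on a normal projective variety. By Zhang \cite{Zh}, its essential minimum is at least the normalized height of the variety. By Balla\"y \cite[Theorem 1.2]{Ba}, its essential minimum is the supremum of $-\frac1k\log\|s\|_{\sup}$ over the non-zero integral sections $s$ of its $k$-th powers.

\begin{prop}\label{lower}
Statement (i) of Theorem~\ref{main} holds, and $\mu_g\geq\hh_g$.
\end{prop}
\begin{proof}
Let $\nu=-\inf_f\sup u_f$, and let $\mu(b)$ be the essential minimum of $\overline\lambda_b$. Clearly $\nu\leq\mu_g\leq\mu(b)<\infty$.

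Let $\varepsilon>0$ be rational and put $S=\sup\|e_M\|$. By Lemma~\ref{aux}, for large $b$ we have $\max(\tau-b,0)\leq\varepsilon\log(S/\|e_M\|)$ everywhere. For $t<\mu(b)$, Balla\"y's theorem gives an integral form $f\neq0$ of some weight $k$ with $\|f\|_b\leq e^{-kt}$. Taking a power, we may assume that $\varepsilon k\in\Z$. The cusp form $fe_M^{\varepsilon k}$ has weight $k(1+4M\varepsilon)$ and norm at most $e^{-kt}S^{\varepsilon k}$. Hence $\mu(b)-\varepsilon\log S\leq(1+4M\varepsilon)\nu$.

It follows that $\nu=\mu_g=\lim_{b\to\infty}\mu(b)$. Finally $\mu(b)\geq\hh(b)\geq\hh_g$, by Zhang's inequality and Lemma~\ref{trunc}.
\end{proof}

\begin{defn}\label{vol}
Let $s_1,\ldots,s_r$ be modular forms of positive weights, not all zero. Raise them to powers $s_i'$ of a common weight $w$, and let $w\mathcal M$ be the moving part of the resulting linear system, on the blow-up of its base ideal. The \emph{volume} of the family is $V=\mathcal M^N/\lambda^N\in[0,1]$. It does not depend on $w$.
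\end{defn}

\begin{prop}\label{family}
Suppose that the $s_i$ are integral and that $u_{s_i}\leq-t$ for all $i$, with $t\geq0$. Then $tV\leq\hh_g+1+Cg^2(1-V)$.
\end{prop}
\begin{proof}
By Lemmas~\ref{red}, \ref{aux} and \ref{trunc} we can take $b=Cg^2$ such that $\hh(b)\leq\hh_g+1$. Write $\overline L(a)$ for $\overline L$ with its metric multiplied by $e^{-a}$. Then $\overline L_1=\overline\lambda_b(b+1)$ is arithmetically nef, because its metric is semi-positive and at most $\|\cdot\|_0$.

Blow up the ideal of the $s'_i$ over $\Z$ and give $\mathcal M$ the Fubini--Study metric. Put $a=t+b+1-(\log r)/w$, with $w$ large. Then $\overline{\mathcal M}$ and $\overline L_2=\overline{\mathcal M}(a)$ are nef. The canonical section of the exceptional divisor shows that $\overline L_1-\overline L_2$ is effective. Therefore
\[
\overline L_1^{N+1}\geq\overline L_2^{N+1}\geq(N+1)\,a\,\mathcal M^N.
\]
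Letting $w\to\infty$, we obtain $\hh(b)+b+1\geq(t+b+1)V$.
\end{proof}

\section{The upper bound}
Since $\mu_g$ is finite, we may assume that $g$ is large. We identify the Siegel space with the bounded domain $\D$ of complex symmetric matrices $W$ of operator norm $\|W\|_{\rm op}<1$, on which $G=\Sp_{2g}(\R)$ acts. Balls $B(W,r)$ refer to the Euclidean norm $|W|^2=\tr W\overline W$. Put
\[
\rho(W)=-\tfrac12\log\det(1-W\overline W)=\sum_{n\geq1}\frac{\tr(W\overline W)^n}{2n}.
\]
Then $\omega=dd^c\rho$. On $B(0,\frac12)$ we have $\frac12|W|^2\leq\rho\leq|W|^2$, and the derivatives of $\rho$ of order $\leq3$ are bounded by $C$.

For a form $f$ of weight $k$ and for $\gamma\in G$, there is a holomorphic function $f^\gamma$ on $\D$ with $\|f\|(\gamma W)=|f^\gamma(W)|e^{-k\rho(W)}$. So $u_f\circ\gamma+\rho$ is plurisubharmonic (psh). Note also that, for fixed $W$, the map $\gamma\mapsto\gamma W$ sends the Haar probability measure of $\Gamma\backslash G$ to $dx$.

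\subsection{Hecke norms}
\begin{lem}\label{L2}
If $f\neq0$ is an integral cusp form with $u_f\leq0$, then $\|u_f\|_{L^2(dx)}\leq C^g$.
\end{lem}
\begin{proof}
Write $u=u_f$, and let $k$ be the weight of $f$. We begin with a classical use of the maximum principle (cf. \cite{PY}). Let $X_0+iY_0$ be a reduced point where $u$ is maximal. Let $T$ minimize $a=\tr TY_0$ among the indices of the non-zero Fourier coefficients. The function $f(X_0+zY_0)e^{-2\pi iaz}$ is bounded on ${\rm Im}\,z\geq\frac12$. Comparing its value at $i$ with its boundary values gives $e^{\pi a}\leq2^{gk/2}$. Hence $\tr T\leq C^gk$. The $T$-th coefficient has modulus at least $1$, so
\[
u(X_1+i1_g)\geq-C^g
\]
for some $X_1$ with entries in $[-\frac12,\frac12]$.

For $x=\gamma0$ put
\[
m(x)=g-\sup_{\|W\|_{\rm op}\leq1/2}u(\gamma W)\geq g,\qquad v=u\circ\gamma+\rho-g.
\]
The function $v$ is psh, and it is negative for $\|W\|_{\rm op}\leq\frac9{10}$. Its supremum on $\|W\|_{\rm op}\leq r$ is convex in $\log r$. If $x'=\gamma W'$ with $\|W'\|_{\rm op}\leq\frac12$, then the ball defining $m(x')$ lies in $\gamma\{\|W\|_{\rm op}\leq\frac45\}$. So convexity gives $m(x)\leq Cm(x')$. By the Cartan decomposition, two points $\gamma0$ and $\gamma'0$ are joined by at most $1+C\log\|\gamma^{-1}\gamma'\|$ such steps. Starting from $X_1+i1_g$ and using Lemma~\ref{red}, we get
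\[
m(x)\leq C^g(1+y)^C.
\]

By convexity again, there is $W_0$ with $|W_0|\leq1/(10N)$ and $|v(W_0)|\leq Cm(x)\log g$. For a negative subharmonic function on the unit disc, the quadratic mean on any circle $|z|=r\leq\frac12$ is at most $C$ times the absolute value at $0$. This follows from the Riesz representation, since it holds for the Green and Poisson kernels. We apply it on each complex line through $W_0$. The ball $B(W_0,(1+1/N)/10)$ contains $B(0,1/10)$, with volume ratio at most $e^2$. So the mean of $u(\gamma W)^2$ over $B(0,1/10)$ is at most $Cm(x)^2\log^2g$. Integrating over $\Gamma\backslash G$ and using Lemma~\ref{red}, we obtain the result.
\end{proof}

\begin{prop}\label{hecke}
Let $f\neq0$ be an integral cusp form with $u_f\leq-t\leq0$. For every $n\geq1$ there is an integral cusp form $F\neq0$ such that
\[
u_F\leq-t+ng\log2,\qquad\Big\|u_F-\int u_F\,dx\Big\|_{L^2}\leq\big(C(2n+1)2^{-n}\big)^g.
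\]
\end{prop}
\begin{proof}
Let $k$ be the weight of $f$, let $a={\rm diag}(2^n1_g,2^{-n}1_g)$, and put
\[
F=\prod_{\gamma\in\Gamma\backslash\Gamma a\Gamma}2^{ngk}f|_k\gamma.
\]
Using block upper triangular representatives, we see that the factors have algebraic integers as Fourier coefficients and are permuted by Galois conjugation. So $F$ is integral. We have $u_F=T_au_f+ng\log2$, where $T_a$ is the Hecke operator normalized to preserve constants.

We bound $T_a$ as in \cite{COU}. By Oh's theorem \cite[Theorem 1.1]{Oh}, applied to the strongly orthogonal system of the $g$ positive long roots, the following holds in any unitary representation of $\Sp_{2g}(\Q_2)$ without invariant vectors. The matrix coefficients at $a$ of spherical unit vectors are at most $\Xi^g$, where $\Xi\leq(2n+1)2^{-n}$ is the value at ${\rm diag}(2^n,2^{-n})$ of the Harish-Chandra function of ${\rm SL}_2(\Q_2)$. By strong approximation this applies to the functions of mean zero on $\Sp_{2g}(\Z[\frac12])\backslash(G\times\Sp_{2g}(\Q_2))$. So $T_a$ has norm at most $\Xi^g$ on the functions of mean zero in $L^2(dx)$. We conclude by Lemma~\ref{L2}.
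\end{proof}

\subsection{Integral derivatives}
We regard a form $f$ of weight $k$ as the $\Gamma$-invariant function $t^kf(Z)$ on the total space of $\lambda^{-1}$. Put $q_{ij}=e^{2\pi iZ_{ij}}$, and let $\varphi_0,\ldots,\varphi_N$ be as in Lemma~\ref{aux}. The volume form $t^{-g-1}\frac{dt}t\bigwedge_{i\leq j}\frac{dq_{ij}}{q_{ij}}$ is $G$-invariant. Dividing $d\varphi_0\wedge\cdots\wedge d\varphi_N$ by it, we get a non-zero integral form $J$ of weight $k_J=g+1+\sum k_i$. Where $J\neq0$, the $\varphi_i$ are local coordinates. For a form $F$ of weight $K$ and a multi-index $\alpha$, put
\[
F_\alpha=\frac{J^{2|\alpha|}}{\alpha!}\frac{\partial^\alpha F}{\partial\varphi^\alpha}.
\]

\begin{lem}\label{deriv}
Let $F$ be an integral cusp form of weight $K$.

(i). $F_\alpha$ is an integral modular form, of weight between $K$ and $K+2|\alpha|k_J$.

(ii). $\log\|F_\alpha\|\leq\log\sup\|F\|+K+C^g|\alpha|$.

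(iii). Let $b_j=\max_{|\alpha|\leq j}\|F_\alpha\|$. There is a constant $C'$, depending on $g$, $F$ and $j$, such that for all $\gamma\in G$ and $r\leq\frac14$,
\[
\|J\|(\gamma0)^{2j}\sup_{B(0,r)}|F^\gamma|\leq C'\big(b_j(\gamma0)+r^j\big).
\]
\end{lem}
\begin{proof}
The function $F_\alpha$ is $\Gamma$-invariant and homogeneous of degree $K+\sum\alpha_i(2k_J-k_i)$. In a local chart $z$, write the map $(\varphi_i)$ as $\Phi(z)=\Phi(0)+Az+Q(z)$, with $Q$ of order $\geq2$, and put $d=\det A$. As in the usual proof of Hensel's lemma, the equation $\Phi(z)=\Phi(0)+d^2y$ is solved by $z=dz'$, where
\begin{equation}\label{hensel}
z'={\rm adj}(A)\big(y-d^{-2}Q(dz')\big).
\end{equation}
The coefficient of $y^\alpha$ in $F(z(y))$ is $(d/J)^{2|\alpha|}F_\alpha$.

First use the chart $(t(1+z_0),q_{ij}(1+z_{ij}))$, in which $d=t^{-g-1}J$. The Taylor coefficients of $\Phi$ and $F$ in this chart are holomorphic functions of the base point, with integral Fourier expansions. Solving (\ref{hensel}) by iteration involves only ring operations on them. This proves (i).

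Next use the chart in which a form $f$ of weight $k$ becomes $e^{kz_0}f^\gamma(W)$, for $z=(z_0,W)$ with $|z|\leq\frac12$. This function is bounded by $e^k\sup\|f\|$. Here $|d|/\|J\|(\gamma0)$ is a constant of size $e^{O(g^2)}$, which comes from the Cayley transform. Choose $L=\exp(C^g)$ larger than this constant, its inverse, $|d|$, $\|{\rm adj}A\|$ and $\sup|\Phi|$, for all $\gamma$. For $|y|\leq L^{-5}$, the right side of (\ref{hensel}) is a contraction of the ball $|z'|\leq L^{-3}$. So $z(y)$ is holomorphic there, with $|z(y)|\leq L^{-2}$. Cauchy's inequality gives (ii).

Finally, $F$ agrees up to order $j$ at $z=0$ with
\[
\sum_{|\alpha|\leq j}F_\alpha(0)\,J(0)^{-2|\alpha|}\big(\Phi(z)-\Phi(0)\big)^\alpha.
\]
As $F$, $\Phi$ and $J(0)$ are bounded uniformly in $\gamma$, this gives (iii).
\end{proof}

\subsection{A potential of almost full mass}
The next proposition will bound the volume of the family $(F_\alpha)$ from below. Its proof combines Kiselman's method of attenuating singularities \cite{Ki} (cf. also \cite{Dem}) with Richberg's gluing \cite{Ri}. The point is that all losses are polynomial in $g$.

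\begin{prop}\label{mass}
Let $\eta=g^{-5}$ and $0<c\leq g^{-15}$. Let $F\neq0$ be a cusp form of weight $K$ with $\|u_F-\overline u\|_{L^1}\leq c^{10}$ for some $\overline u\in\R$. Then there is a $\Gamma$-invariant function $\Psi\geq u_F$ on $\D$ such that:

(i). $(1+\eta)\rho+\Psi$ is psh;

(ii). $\Psi(\gamma0)\leq\frac1K\log\sup_{B(0,r)}|F^\gamma|-c\log r+1$ for all $\gamma\in G$ and $0<r\leq c$;

(iii). on the open set of $A_g(\C)$ where $\Psi$ is locally bounded, the measure $((1+\eta)\omega+dd^c\Psi)^N$ has mass at least $(1-g^{-3})\int\omega^N$.
\end{prop}
\begin{proof}
Put $v_\gamma=\frac1K\log|F^\gamma|=u_F\circ\gamma+\rho$. Let $A_rv(W)$ denote the mean of $v$ over $B(W,r)$. For psh $v$, it is a convex non-decreasing function of $\log r$. By Kiselman's minimum principle, the function
\[
\Psi_\gamma(W)=\inf_{0<r\leq c}\big(A_rv_\gamma(W)-c\log(r/c)\big)\geq v_\gamma(W)
\]
is psh on $B(0,\frac14)$. Put $w_0=1/(10N)$.

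\emph{Step 1: change of chart.} We claim that if $\gamma W=\gamma'0$ and $|W|\leq w_0$, then
\begin{equation}\label{chart}
\Psi_\gamma(W)-\rho(W)\leq\Psi_{\gamma'}(0)+Cc\log g.
\end{equation}
Put $\sigma=\gamma'^{-1}\gamma$, $v=v_{\gamma'}$ and $a(R)=A_Rv(0)$. Since $\rho-\rho\circ\sigma$ is pluriharmonic, we have $A_rv_\gamma(W)-\rho(W)=A_r(v\circ\sigma)(W)$.

Let $R\leq c$, and put $s=R/12$, $s'=(1+1/N)s$ and $\nu=a(R)-a(R/e)$. The spherical mean of $v$ about $0$ is convex in the logarithm of the radius. Its slope at $s'$ is $s'^2/(2N)$ times the mean of $\Delta v$ on $B(0,s')$. This slope is at most $2\nu$, because $2s'\leq R/e$. For $|z|\leq s/N$ we have $B(z,s)\subset B(0,s')$, with volume ratio at most $e^2$. So the psh function $\widetilde v=A_sv\geq v$ has Laplacian at most $\Theta=CN\nu/s^2$ on $B(0,s/N)$. Hence $\Theta|z|^2-\widetilde v$ is psh on that ball.

For $r=s/(2N)$, the map $\sigma$ sends $B(W,r)$ into $B(0,s/N)$ and sends $W$ to $0$. The mean value inequality therefore gives
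\[
A_r(v\circ\sigma)(W)\leq A_r(\widetilde v\circ\sigma)(W)\leq\widetilde v(0)+\Theta s^2/N^2\leq a(R)+C\nu.
\]
Thus
\[
\Psi_\gamma(W)-\rho(W)\leq a(R)-c\log(R/c)+C\nu+c\log(24N).
\]
If the infimum defining $\Psi_{\gamma'}(0)$ is attained at $R$, then $\nu\leq c$, and (\ref{chart}) follows. Otherwise let $R\to0$. Then either $\nu\to c$, or $\nu$ tends to a finite limit $>c$ and the right side tends to $-\infty$. In both cases we get (\ref{chart}).

\emph{Step 2: gluing.} Define
\[
\Psi(x)=\sup\{\Psi_\gamma(W)-(1+\eta)\rho(W):\ \gamma W=x,\ |W|\leq w_0\}.
\]
This function is $\Gamma$-invariant and upper semi-continuous, and $\Psi\geq u_F$. We have $\eta w_0^2/8>Cc\log g$. So by (\ref{chart}), the terms with $|W|\geq w_0/2$ do not exceed the term with $W=0$. Near any point, $\Psi$ is therefore the supremum of a fixed family of functions $(\Psi_\gamma-(1+\eta)\rho)\circ\gamma^{-1}$. This proves (i). Statement (ii) follows from (\ref{chart}) and the definition of $\Psi_\gamma(0)$.

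\emph{Step 3: $\Psi$ is almost constant on most small balls.} Call $\gamma$ good if the mean of $|u_F\circ\gamma-\overline u|$ over $B(0,(1+1/N)c)$ is at most $c^5$. The good elements have measure at least $1-c^5$ in $\Gamma\backslash G$. Put $u_0=\overline u+A_c\rho(0)$. We claim that for good $\gamma$,
\begin{equation}\label{const}
|\Psi\circ\gamma-u_0|\leq\varepsilon:=Cc^5\qquad\text{on }B(0,cw_0).
\end{equation}

Let $x\in\gamma B(0,cw_0)$, and suppose that $x=\gamma'W$ with $|W|\leq w_0$. At a point $W'$, the invariant norm on tangent vectors lies between $1$ and $(1-|W'|^2)^{-1}$ times the Euclidean norm. So $\gamma^{-1}\gamma'$ maps $B(W,c)$ into $B(0,(1+1/N)c)$, with real Jacobian at least $\frac12$. With $c'=(1-1/N)c$ it follows that
\begin{equation}\label{means}
|A_r(u_F\circ\gamma')(W)-\overline u|\leq\varepsilon\qquad\text{for }c'\leq r\leq c.
\end{equation}
The function $A_c\rho-\rho$ is even, with second derivative at most $Cc$. Hence $A_c\rho(W)-(1+\eta)\rho(W)\leq A_c\rho(0)$. Taking $r=c$ in (\ref{means}), we get $\Psi(x)\leq u_0+\varepsilon$.

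For the other inequality take $W=0$, and put $a(r)=A_rv_{\gamma'}(0)$. By (\ref{means}),
\[
a(c)-a(c')\leq2\varepsilon+c^2\leq c\log(c/c').
\]
By convexity, the infimum defining $\Psi_{\gamma'}(0)$ may therefore be taken over $[c',c]$. On this interval $A_r\rho(0)-c\log(r/c)\geq A_c\rho(0)$. So $\Psi(x)\geq\Psi_{\gamma'}(0)\geq u_0-\varepsilon$, which proves (\ref{const}).

\emph{Step 4: the mass.} Put $\Omega_t=\{\rho<t\}$, $t=(cw_0)^2/4$ and $t'=t-2\varepsilon/\eta$. For good $\gamma$, consider the bounded psh functions
\[
V_1=(1+\eta)\rho+\Psi\circ\gamma-u_0,\qquad V_2=\rho+\eta t-\varepsilon
\]
on $\Omega_t$. By (\ref{const}), $\liminf(V_1-V_2)\geq0$ at $\partial\Omega_t$, while $V_1<V_2$ on $\Omega_{t'}$. The comparison principle \cite{BT} gives
\[
\int_{\Omega_t}(dd^cV_1)^N\geq\int_{\Omega_{t'}}\omega^N\geq(t'/t)^{2N}e^{-2(g+1)t}\int_{\Omega_t}\omega^N\geq(1-c)\int_{\Omega_t}\omega^N.
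\]
Here we used that $(t'/t)\Omega_t\subset\Omega_{t'}$, and that $\omega^N$ is a constant multiple of $e^{2(g+1)\rho}$ times Lebesgue measure.

For any $\Gamma$-invariant measure on $\D$, the average over $\gamma\in\Gamma\backslash G$ of the mass of $\gamma\Omega_t$ is a fixed multiple of the total mass on $A_g(\C)$. Averaging the last inequality, we obtain (iii), since $(1-c)(1-c^5)\geq1-g^{-3}$.
\end{proof}

\subsection{Proof of the main theorem}
By Proposition~\ref{lower} and Corollary~\ref{asym}, it only remains to prove that $\mu_g\leq\hh_g+Cg$.

Put $\eta=g^{-5}$ and $\theta=C_1^{-g}$. Here $C_1$ is an absolute integer, so large that $2\theta k_J\leq g^{-10}$ and that $\theta C^g\leq1$ for the constant of Lemma~\ref{deriv}(ii). Put $c=\eta\theta$. Then choose an absolute constant $n$ such that the $L^2$-bound of Proposition~\ref{hecke} is at most $c^{10}$.

Let $t=\mu_g-1$. As $g$ is large, the lower bound gives $t\geq ng\log2+2$. By Propositions~\ref{lower} and \ref{hecke}, there is an integral cusp form $F$ with $u_F\leq-t+ng\log2$ which satisfies the hypothesis of Proposition~\ref{mass}. Replacing $F$ by a power, we may assume that its weight $K$ is such that $j=\theta K$ is an integer. By Lemma~\ref{deriv}, the forms $F_\alpha$ with $|\alpha|\leq j$ are integral and satisfy
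\[
u_{F_\alpha}\leq-t_1,\qquad t_1=\frac{t-ng\log2-2}{1+\eta}.
\]

We now estimate the volume $V$ of this family. Put $\psi=\max_{|\alpha|\leq j}u_{F_\alpha}$, and let $\Psi$ be given by Proposition~\ref{mass}. Combine part (ii) of that proposition with Lemma~\ref{deriv}(iii), taking $r=c\,(b_j/\sup b_j)^{1/j}$. Since $c/j=\eta/K$, we get
\[
\Psi+2\theta\log\|J\|\leq\frac{1-\eta}K\log b_j+C'\leq(1-\eta)\psi+C'',
\]
where $C'$ and $C''$ do not depend on the point. The last inequality holds because the $F_\alpha$ have bounded norm and weight at least $K$.

Put $\eta'=2\eta+2\theta k_J\leq3\eta$, and consider the positive currents
\[
T_1=(1+\eta)\omega+dd^c\Psi+2\theta\,[{\rm div}J],\qquad T_2=(1-\eta)(\omega+dd^c\psi)+\eta'\omega_0.
\]
We pull them back to a smooth compactification of the level $3$ cover on which the base ideal of the family is principal. They extend to positive currents in the same cohomology class. As $\tau$ is bounded below, the inequality above says that $T_1$ is more singular than $T_2$. The potentials of both currents are locally bounded outside a divisor. In this situation the non-pluripolar mass of $T_1^N$ is at most that of $T_2^N$ (cf. \cite[Theorem 1.16]{BEGZ}). With $\mathcal M$ as in Definition~\ref{vol}, Proposition~\ref{mass}(iii) then gives
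\[
(1-g^{-3})\lambda^N\leq\big((1-\eta)\mathcal M+\eta'\lambda\big)^N\leq\mathcal M^N+\big((1+3\eta)^N-1\big)\lambda^N,
\]
where we used $\mathcal M^i\lambda^{N-i}\leq\lambda^N$. Hence $V\geq1-Cg^{-3}$.

Proposition~\ref{family} now yields $t_1\leq\hh_g+C$. Therefore $\mu_g\leq\hh_g+ng\log2+C$, and Theorem~\ref{main} is proved. \qed

\end{document}
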